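\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\syn}{syn}
\DeclareMathOperator{\polylog}{polylog}

\title{On Power-Law Mod 2 Systolic Freedom of a Fixed Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The mod 2 $k$-systole of a triangulated manifold is the least number of
simplices in a $k$-cycle that does not bound. We fix the manifold and ask how
large its systoles can be in a bounded-degree triangulation with $N$ simplices,
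or equivalently in a metric of bounded geometry and volume $N$. The product of
two complementary systoles is known to reach $N^{1+\eps}$ along certain
sequences of increasingly complicated manifolds. We show that it does so on
\emph{every} closed smooth manifold, in every pair of complementary dimensions
$p,q\ge2$ with non-zero homology. By a theorem of Alpert, Balitskiy and Guth, no
other pair is possible. In the middle dimension we obtain the optimal exponent:
every closed $2p$-manifold with $p\ge2$, and in particular every closed smooth
4-manifold, has bounded-degree triangulations with $p$-systole at least
$N/\polylog N$. The same bound holds for both systoles of $S^p\times S^q$. The
construction stores a 0-1 matrix in linking numbers, an idea taken from a
hardness reduction of Chambers, Parsa and Schreiber.
\end{abstract}

\section{Introduction}

A homology class contains cycles of many different sizes, and the smallest one
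tells us how prominent the corresponding feature of the space is. The size of
the smallest $k$-cycle that does not bound is called the \emph{$k$-systole},
written $\sys_k$. On a torus made of $N$ triangles, for instance, some
non-trivial loop always has $O(\sqrt N)$ edges. The intuitive reason is that two
loops which cross each other span a grid, and the area of a grid is the product
of its sides. The same intuition suggests that a manifold of dimension $m=p+q$
should satisfy
\begin{equation}\label{e:loewner}
  \sys_p\cdot\sys_q=O(\vol).
\end{equation}
In higher dimensions this can fail, and its failure is called \emph{systolic
freedom}.

We work throughout with $\Z_2$ coefficients. Freedom is hard to obtain in this
setting, because any two nearby sheets of a cycle can be cancelled against each
other. Freedman~\cite{Fr} found the first examples. He also proposed to measure
freedom by rescaling the metric to have bounded local geometry and then
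comparing the two sides of~\eqref{e:loewner}. In his examples the ratio grows
more slowly than the logarithm of the volume. He asked whether manifolds are
``nearly'' rigid, in the sense that the ratio grows very slowly whichever family
of metrics is used~\cite[Section~3]{Fr}. If the manifold may change along with
the metric, then Freedman and Hastings~\cite{FH} showed that the ratio can grow
like a power of the volume. In this paper the manifold is given, and only its
metric or triangulation may change.

\subsection{Contributions}

Let $X$ be a closed smooth manifold of dimension $m=p+q$ with $H_p(X)\ne0$. We
construct bounded-degree triangulations of $X$, with an arbitrarily large number
$N$ of simplices, that have the following systoles.
\begin{itemize}
\item If $X=S^p\times S^q$ and $p,q\ge2$, then $\sys_p$ and $\sys_q$ are both at
least $N/\polylog N$ (Theorem~\ref{t:spheres}).
\item If $X$ is arbitrary and $p=q\ge2$, then $\sys_p\ge N/\polylog N$
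(Theorem~\ref{t:middle}).
\item If $X$ is arbitrary and $p>q\ge2$, then $\sys_p\ge N/\polylog N$ and
$\sys_q\ge N^{1/(m+1)}/\polylog N$ (Theorem~\ref{t:general}).
\end{itemize}
The same statements hold for Riemannian metrics of bounded geometry, with the
volume in place of $N$. Together with~\cite{ABG}, they decide for every closed
manifold and every pair of complementary dimensions whether there is power-law
freedom (Corollary~\ref{c:all}). To our knowledge, the literature contains no
fixed manifold with power-law freedom mod 2.

A cycle has only $O(N)$ simplices, so the first two bounds are optimal up to the
polylogarithmic factor. We do not determine that factor, nor the optimal
exponent in the third case.

Our starting point is the reduction of Chambers, Parsa and Schreiber~\cite{CPS}.
They draw a link whose linking numbers are the entries of a given matrix. In the
basis of meridians, the homology relations of the link complement then become
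the corresponding linear system. They conclude that optimal cycles are hard to
\emph{compute}. We apply the same encoding to the matrix of an error-correcting
code, and conclude that optimal cycles are \emph{large}. A link of this kind can
be drawn inside a given manifold, and we use it only to guide the choice of a
metric. This is why the topology never changes.

\subsection{Related work}

With integer coefficients, freedom was discovered by Gromov~\cite{Gr} and
extended to large classes of manifolds by Babenko, Katz and
Suciu~\cite{BK,BKS,KS99}. Like~\cite{BK}, we modify the metric near submanifolds
that generate homology. The lower bounds in that line of work come from
calibrations, which do not apply mod 2.

With $\Z_2$ coefficients, Freedman~\cite{Fr} proved freedom for $S^2\times S^1$
and $S^2\times S^2$. The quantitative version by Freedman, Meyer and
Luo~\cite{FML} gains a factor of order $\sqrt{\log\vol}$. For $\mathbb{CP}^2$,
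freedom at any rate is posed as a question in~\cite{Fr,KS01};
Theorem~\ref{t:middle} covers this manifold too, although our concern here is
the rate.

Power laws have been obtained for sequences of manifolds. Freedman and
Hastings~\cite{FH} turn quantum codes into 11-manifolds with
$\sys_4\cdot\sys_7\ge\vol^2/\polylog\vol$, and their method extends to $q\ge4$,
$p\ge7$. See~\cite{Zhu} for further constructions from codes. Fraczyk and
Lowe~\cite{FL} obtain a power law for congruence covers of octonionic hyperbolic
manifolds. In the other direction, Alpert, Balitskiy and
Guth~\cite{ABG} prove that for every $\eps>0$, closed $m$-manifolds of bounded
geometry with $H_1\ne0$ satisfy
\begin{equation}\label{e:abg}
  \sys_1\cdot\sys_{m-1}\le c(m,\eps)\vol^{1+\eps}.
\end{equation}
They point out that their methods say nothing about dimensions $2$ and $3$.

The coding theory that we use is not new. Twisted circle bundles appear as codes
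in the work of Hastings, Haah and O'Donnell~\cite{HHO}. Lemma~\ref{l:shifts} is
the Alon--Roichman theorem~\cite{AR} for cyclic groups. Lemma~\ref{l:system}
adapts the distance argument of Panteleev and Kalachev~\cite{PK}, which builds
on expander codes~\cite{SS}. We prove the versions we need. Our contribution is
to realize this algebra, already in dimension four, by a metric on a prescribed
manifold.

\section{Background}

Manifolds are smooth, and $X$ is always closed, connected and of dimension $m$.
Our constructions depend on a large integer $\ell$. Implied constants may depend
on $X$ and on other fixed choices, but not on $\ell$. A quantity is
\emph{polylogarithmic} if it is at most $(\ln\ell)^{O(1)}$.

\subparagraph{Cycles and intersections}
Chains are smooth singular chains mod 2. A cycle is \emph{trivial} if it is a
boundary. An arbitrarily small perturbation makes a cycle transverse to any
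finite list of chains, and we always assume that this has been done. For a
$k$-cycle $z$ and an $(m-k)$-chain $\sigma$, let $z\cdot\sigma\in\Z_2$ be the
parity of their number of intersections. It vanishes if $\sigma$ is a boundary.
By Poincar\'e duality, $z$ is trivial if $z\cdot\sigma=0$ for a set of cycles
$\sigma$ spanning $H_{m-k}(X)$. By a theorem of Thom~\cite{Th}, every class in
$H_k(X)$ with $k\le m/2$ is represented by a closed embedded submanifold.

\subparagraph{Bounded geometry}
A metric has \emph{bounded geometry} if its sectional curvatures lie in $[-1,1]$
and its injectivity radius is at least $1$. Such a metric on $X$ admits a smooth
triangulation with the following properties, where $C$ depends only on $m$;
see~\cite{BDG,Bo}, \cite[Theorem~1.1.1]{FH} and~\cite[Section~1]{ABG}.
\begin{itemize}
\item Each vertex lies in at most $C$ simplices.
\item Each simplex has diameter and volume at most $C$, and the number $N$ of
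simplices is within a factor $C$ of $\vol(X)$.
\item A $k$-cycle of volume $V$ is homologous to a simplicial cycle with at most
$CV$ simplices.
\end{itemize}
We call this an \emph{associated triangulation}. Its systoles, counted in
simplices, agree with the Riemannian systoles up to constant factors.

\subparagraph{Tame metrics}
A family of metrics $g$, depending on $\ell$, is \emph{tame} if the following
holds for some polylogarithmic $\Lambda$. Every point is the centre of a chart,
defined on a Euclidean ball of radius $1/\Lambda$, in which the entries of $g$
and $g^{-1}$ and the first two derivatives of $g$ are bounded by $\Lambda$. The
curvature of a tame metric is polylogarithmic. Once it is scaled into $[-1,1]$,
unit balls have volume at least $1/\polylog\ell$, and so the injectivity radius
is at least $1/\polylog\ell$ by the estimate of Cheeger, Gromov and
Taylor~\cite[Section~4]{CGT}. Hence a tame metric acquires bounded geometry when
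lengths are multiplied by any sufficiently large power of $\ln\ell$.

\section{Systoles and small cycles}

\subsection{Problem definition}

Let $1\le k\le m-1$ and $H_k(X)\neq0$. We define the \emph{freedom exponent}
\[
  \fr_k(X)=\limsup_{\vol(g)\to\infty}
  \frac{\ln\big(\sys_k(g)\cdot\sys_{m-k}(g)\big)}{\ln\vol(g)},
\]
where $g$ ranges over the metrics of bounded geometry on $X$. Scaling up a fixed
metric shows that $\fr_k(X)\ge1$, and an associated triangulation shows that
$\fr_k(X)\le2$. We say that $X$ has \emph{power-law freedom} in dimensions
$(k,m-k)$ if $\fr_k(X)>1$. The problem is to decide when this happens.

\subsection{The size of a cycle}

For the rest of the paper we set
\[
  d=\lceil3200\ln\ell\rceil,\qquad \delta=(\ln\ell)^{-2}.
\]
Note that $\delta=o(1/d)$. The \emph{size} of a cycle is the least number of
open balls of radius $\delta$ that cover its support. Small perturbations do not
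increase it.

\begin{lemma}\label{l:scale}
Let $g$ be a tame metric on $X$ of volume $O(\ell)$. Then some multiple $g'$ of
$g$ has bounded geometry and volume at most $\ell\polylog\ell$, and has the
following property. If every non-trivial $k$-cycle with connected support has
size at least $n$ for $g$, then $\sys_k(g')=\Omega(n)$.
\end{lemma}

\begin{proof}
Multiply lengths by a power of $\ln\ell$ that gives bounded geometry and exceeds
$C/\delta$. Each simplex of an associated triangulation then lies in a
$\delta$-ball of $g$. A non-trivial simplicial cycle has a non-trivial connected
component, and so it has at least $n$ simplices.
\end{proof}

\subsection{A linear system on the circle}

The intersection numbers of a cycle with certain test chains will satisfy a
linear system, which we study first. Let $A$ be a $d\times d$ matrix with 0-1
entries and zero diagonal. A \emph{word} is a triple
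$y=(y_0,y^-,y^+)\in\Z_2\times\Z_2^d\times\Z_2^d$. Its \emph{weight} is the
number of ones in $(y^-,y^+)$, and its \emph{syndrome} is
\[
  \syn_A(y)=y_0\mathbf 1+y^-+A(y^-+y^+)\in\Z_2^d,
\]
where $\mathbf 1$ is the all-ones vector. We call $A$ \emph{good} if every
non-zero word with zero syndrome has weight at least $d/5$. Let $\bar A$ be the
matrix with zero diagonal and $\bar A_{ij}=1-A_{ji}$ for $i\ne j$.

\begin{lemma}\label{l:matrix}
For large $d$ there is a matrix $A$ such that $A$ and $\bar A$ are both good.
\end{lemma}

\begin{proof}
Choose the off-diagonal entries of $A$ independently and uniformly. Then
$\bar A$ has the same distribution as $A$. Fix a non-zero word of weight less
than $d/5$. If $y^-=y^+$, then zero syndrome would force
$y^-=y^+=y_0\mathbf 1$, which is impossible for such a word. If $y^-_j\ne y^+_j$
for some $j$, then the $d-1$ coordinates $i\ne j$ of the syndrome are
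independent and uniform. The binary entropy of $1/10$ is less than $0.47$, so
there are at most $2^{0.94d+1}$ words to consider. The probability that $A$ or
$\bar A$ is not good is thus at most $2\cdot2^{0.94d+1}\cdot2^{1-d}<1$.
\end{proof}

\begin{lemma}\label{l:shifts}
There are $s_1,\dots,s_d\in\{0,\dots,\ell-1\}$ such that for every
$P\subset\Z_\ell$ with $|P|\le\ell/40$, the number of triples $(t,j,\pm)$ with
$t\in P$ and $t\pm s_j\in P$ is at most $d|P|/10$.
\end{lemma}

\begin{proof}
The operator $f\mapsto\sum_j(f(\cdot+s_j)+f(\cdot-s_j))$ on real functions on
$\Z_\ell$ has eigenvalues $2\sum_j\cos(2\pi ks_j/\ell)$, for $k\in\Z_\ell$.
Choose the $s_j$ independently and uniformly. By Hoeffding's inequality, an
eigenvalue with $k\ne0$ exceeds $d/20$ with probability at most
$e^{-d/3200}\le1/\ell$. So for some choice none of them does. The number of
triples is the value of the quadratic form of the operator on the indicator
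function of $P$. It is at most $2d|P|^2/\ell+d|P|/20\le d|P|/10$.
\end{proof}

We fix $A$ and $s_1,\dots,s_d$ as in these two lemmas. The next lemma uses only
that $A$ is good, so it holds for $\bar A$ as well.

\begin{lemma}\label{l:system}
Let $u_0,\dots,u_d:\Z_\ell\to\Z_2$ and $v:\Z_\ell\to\Z_2^d$, and put
$y(t)=\big(u_0(t),(u_j(t))_{j\ge1},(u_j(t+s_j))_{j\ge1}\big)$. Suppose that
\begin{equation}\label{e:system}
  \syn_A(y(t))=v(t)+v(t+1)\qquad\text{for all }t,
\end{equation}
and that $(y(t),v(t))\ne0$ for at most $n\le\ell/200$ values of $t$. Then there
is a set $B\subset\Z_\ell$ with $|B|\le4n$ such that
$u_0(t)+\dots+u_0(t'-1)=0$ for all integers $t<t'$ whose residues are not in
$B$.
\end{lemma}

\begin{proof}
For $k\ge0$ let $y^k(t)=y(t)+\dots+y(t+k-1)$, and define $u^k_j$ in the same
way. Let $P_k=\{t:y^k(t)\ne0\}$. We show by induction that $|P_k|\le4n$.

The set $P_0$ is empty. If $|P_{k-1}|\le4n$, then $|P_k|\le5n\le\ell/40$. The
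syndrome of $y^k(t)$ is $v(t)+v(t+k)$, which is non-zero for at most $2n$ values
of $t$. For every other $t\in P_k$, the word $y^k(t)$ has weight at least $d/5$.
Its entry $u^k_j(t)$ is also an entry of $y^k(t-s_j)$, and its entry
$u^k_j(t+s_j)$ is also an entry of $y^k(t+s_j)$. So each unit of weight gives a
triple counted in Lemma~\ref{l:shifts}. Therefore
$(|P_k|-2n)\,d/5\le d|P_k|/10$, that is, $|P_k|\le4n$.

The function $u_0^\ell$ is constant and $4n<\ell$, so it is zero. Hence
$G(t)=u_0(0)+\dots+u_0(t-1)$ is well defined on $\Z_\ell$, and
$G(t)+G(t+k)=u_0^k(t)$. Summing over $0\le k<\ell$, we see that at most $4n\ell$
ordered pairs $(t,t')$ have $G(t)\ne G(t')$. Let $B$ be the smaller of
$G^{-1}(0)$ and $G^{-1}(1)$. Then $|B|\ell\le2|B|(\ell-|B|)\le4n\ell$, and $G$
is constant outside $B$.
\end{proof}

\section{An efficient filling for a product of spheres}\label{s:filling}

Let $p,q\ge2$ and let $Z=S^{p-1}\times S^{q-1}$ be a product of unit spheres. In
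this section we put a metric on $Z\times D$, where $D$ is a disc with boundary
of length $\ell$. If $D$ were flat, it would be expensive to carry either sphere
from one point of $\partial D$ to a distant one, but the volume would be of
order $\ell^2$. Our metric keeps the first property and has volume $O(\ell)$.

\subparagraph{The link}
Let $W=Z\times[0,12]$, with the product metric $g_W$ and coordinates $(x,x',h)$.
We refer to $h$ as the height. It helps to picture the case $p=q=2$. There we
draw $d$ horizontal and $d$ vertical circles on a torus, and read the drawing as
a link diagram. The $i$-th vertical circle passes over the $j$-th horizontal
circle if $A_{ij}=1$, and under it otherwise, except that circles with the same
index are fused where they meet.

In general, choose equally spaced points $x_1,\dots,x_d$ on a great circle of
$S^{p-1}$, and likewise $x'_1,\dots,x'_d$ in $S^{q-1}$. For $k=2,3,4$ define the
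cross
\[
  T_i^k=\Big\{(x,x')\in Z:\ \dist(x,x_i)\le\tfrac{k}{2d}\ \text{ or }\
  \dist(x',x_i')\le\tfrac{k}{2d}\Big\}.
\]
Let $D_i$ and $D'_i$ be the closed balls of radius $4/(2d)$ about $x_i$ and
$x'_i$. Let $\varphi_i$ and $\varphi'_i$ be bump functions that equal $1$ on
these balls and vanish beyond radius $5/(2d)$. All bump functions below take
values in $[0,1]$, and those that change over a distance $r$ have $k$-th
derivatives $O(r^{-k})$. Put
\[
  f_i(x,x')=5+3\sum_{j\ne i}(2A_{ij}-1)\,\varphi_i(x)\varphi'_j(x')\in[2,8],
  \qquad \tau_i=h-f_i(x,x').
\]
The $i$-th \emph{sheet} is
$\Omega_i=\{(x,x',h):(x,x')\in T_i^4,\ |\tau_i|\le1\}$.

For $i\ne j$, the crosses $T_i^4$ and $T_j^4$ meet in $D_i\times D'_j$ and
$D_j\times D'_i$. On $D_i\times D_j'$ we have $f_j=5$, while $f_i$ is $8$ if
$A_{ij}=1$ and $2$ otherwise. So the sheets are disjoint, and
\begin{equation}\label{e:cross}
  \Omega_j\text{ lies below }\Omega_i\quad
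  \begin{cases}
  \text{over }D_i\times D'_j&\text{if and only if }A_{ij}=1,\\
  \text{over }D_j\times D'_i&\text{if and only if }\bar A_{ij}=1.
  \end{cases}
\end{equation}
Let $E$ be $Z\times[0,10]$ with the interiors of the sheets removed. Let
$b=\{\mathrm{pt}\}\times S^{q-1}\times\{0\}$. Let
$K_j=\{x=x_j,\ |\tau_j|\le1\}$. This is a cylinder in $\Omega_j$, and its two
ends $b_j^\pm=\{x=x_j,\ \tau_j=\pm1\}$ are spheres in $E$. The next lemma is the
analogue of the meridian relation in~\cite[Section~5]{CPS}.

\begin{lemma}\label{l:link}
In $H_{q-1}(E)$ we have $[b]+[b_i^-]=\sum_jA_{ij}\big([b_j^-]+[b_j^+]\big)$ for
every $i$.
\end{lemma}

\begin{proof}
For $x\notin\operatorname{int}D_j$, let the meridian $\mu_j(x)$ be the boundary
of the box $\{x\}\times D'_j\times\{|\tau_j|\le1\}$. It lies in
$\partial\Omega_j\subset E$. Its class $[\mu_j]$ does not depend on $x$, since
$S^{p-1}\setminus\operatorname{int}D_j$ is connected.

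For $x\in\partial D_j$, the chain
$\{x\}\times(S^{q-1}\setminus\operatorname{int}D'_j)\times\{|\tau_j|\le1\}$ lies
in $\partial\Omega_j$. Its boundary is the sum of $\mu_j(x)$ and the two spheres
$\{x\}\times S^{q-1}\times\{\tau_j=\pm1\}$. These spheres are homotopic in
$\partial\Omega_j$ to $b_j^\pm$. Hence $[\mu_j]=[b_j^-]+[b_j^+]$.

Now consider the cylinder $\{x=x_i,\ 0\le h\le f_i-1\}$, which joins a parallel
copy of $b$ to $b_i^-$. By~\eqref{e:cross}, it crosses $\Omega_j$ in one box if
$A_{ij}=1$, and it misses the interior of $\Omega_j$ otherwise. Removing these
boxes leaves a chain in $E$, which shows that
$[b]+[b_i^-]=\sum_jA_{ij}[\mu_j]$.
\end{proof}

\subparagraph{The metric}
We take the product of $W$ with a circle of length $\ell$, and twist it so that
crossing the $i$-th sheet rotates the circle by $s_i$. Along the rim of a sheet
the twist has to die out. This would create large curvature, so we shrink the
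circle there.

Let $\eta_i$ be a bump function on $Z$ that equals $1$ on $T_i^2$ and vanishes
outside $T_i^3$. Let $\beta:\R\to[0,1]$ be smooth, equal to $0$ on
$(-\infty,-1/2]$ and to $1$ on $[1/2,\infty)$. Define a 1-form on $W$ by
\[
  \alpha=\sum_i s_i\,\eta_i\,\mathrm d(\beta\circ\tau_i).
\]
Its $i$-th term is supported in $Q_i=\{(x,x')\in T_i^3,\ |\tau_i|\le1/2\}$. Let
$F$ be the union of $Z\times[11,12]$ and, for each $i$, the closure of the part
of $Q_i$ that does not lie over $T_i^2$. Then $\alpha$ is closed outside $F$.
The functions $f_i$ are $O(d)$-Lipschitz, and therefore
\begin{equation}\label{e:gap}
  \dist(Q_i,E),\quad\dist(F,E),\quad\dist(F,K_j)\quad\text{are all }\Omega(1/d).
\end{equation}
In particular, these distances are much larger than $\delta$. Let $\xi$ be a
bump function on $W$ that equals $1$ within distance $2\delta$ of $F$ and
vanishes beyond distance $3\delta$. On $W\times\R/\ell\Z$, with circle
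coordinate $\theta$, we set
\[
  g=g_W+\ell^{-2\xi}(\mathrm d\theta+\alpha)^2 .
\]
For $h\le1$ this is a product with a circle of length $\ell$. For $h\ge11$ it is
a product with a circle of length $1$, and we close this end with the product of
$Z$ and a fixed disc. The result is a metric on $Z\times D$, with
$\partial D=\R/\ell\Z$ at height $0$. We call it the \emph{filling}. We always
continue it by a product collar $-1\le h\le0$.

\begin{lemma}\label{l:tame}
The filling is tame and has volume $O(\ell)$.
\end{lemma}

\begin{proof}
The volume form is $\ell^{-\xi}\,\mathrm d\!\vol_W\mathrm d\theta$, which gives
the volume bound. The metric on the cap is fixed. Let $w\in W$ and let $U$ be
the open $\delta$-ball about $w$, with normal coordinates.

Suppose that $U$ meets $F$. Then $\xi=1$ on $U$, and in the coordinate
$\theta'=\theta/\ell$ we have $g=g_W+(\mathrm d\theta'+\alpha/\ell)^2$. Since
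$0\le s_i<\ell$, the form $\alpha/\ell$ and its first two derivatives are
polylogarithmic. The determinant of $g$ is that of $g_W$, so $g^{-1}$ is
polylogarithmic too.

Otherwise $\alpha=\mathrm dG$ on $U$ for some function $G$. The coordinate
$\theta'=\ell^{-\xi(w)}(\theta+G)$ has period at least $1$, and
$g=g_W+\ell^{2(\xi(w)-\xi)}\mathrm d\theta'^2$. Within distance $\delta/\ln\ell$
of $w$, the last coefficient lies between two positive constants and has
polylogarithmic derivatives.
\end{proof}

\subparagraph{Correctness}
We now show that a small cycle can be pushed out of the filling while avoiding
almost any chosen points of $\partial D$. For $t\in\Z_\ell$ let
\[
  R_t=\big(E\times[t,t+1]\big)\cup\bigcup_j
  \big\{(w,\theta):w\in K_j,\ \theta-s_j(1-\beta(\tau_j(w)))\in[t,t+1]\big\}.
\]

\begin{lemma}\label{l:local}
A ball of radius $\delta$ meets $R_t$ for only $O(d)$ values of $t$.
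\end{lemma}

\begin{proof}
We may assume that the ball contains a point over some
$w\in E\cup\bigcup_jK_j$. The projection that forgets $\theta$ is 1-Lipschitz,
so the ball lies over the $2\delta$-ball $U$ about $w$. By~\eqref{e:gap},
$\xi=0$ on $U$. Hence $\mathrm d\theta+\alpha$ has norm $1$ over $U$.

If $U$ misses every $Q_j$, then $\alpha=0$ on $U$ and $\theta$ varies by at most
$2\delta$ on the ball. The points of $R_t$ over $U$ have
$\theta\in[t,t+1]+\{0,s_1,\dots,s_d\}$, which leaves $O(d)$ values of $t$.

If $U$ meets $Q_j$, then $U$ lies in the interior of $\Omega_j$
by~\eqref{e:gap}. So $w\in K_j$, and $\eta_j=1$ on $U$. The function
$\theta-s_j(1-\beta\circ\tau_j)$ then has differential
$\mathrm d\theta+\alpha$, and it varies by at most $2\delta$ on the ball. This
leaves $O(1)$ values of $t$.
\end{proof}

\begin{proposition}\label{p:push}
There is a constant $c>0$ with the following property. Let $X$ be a Riemannian
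$(p+q)$-manifold that contains the filling and its collar. Let $z$ be a $p$-cycle
or a $q$-cycle in $X$ of size $n\le c\ell/d$. Then there is an exceptional
subset of $\partial D$, of length $O(dn)$, such that for every finite non-empty
set $\Theta\subset\partial D$ disjoint from it, $z$ can be changed by a boundary
in $Z\times D$ to a cycle that meets $Z\times D$ only in
$Z\times(\partial D\setminus\Theta)$.
\end{proposition}

\begin{proof}
Suppose first that $z$ is a $p$-cycle. By Lemma~\ref{l:link} there is a
$q$-chain $\sigma_i$ in $E$ with boundary $b+b_i^-+\sum_jA_{ij}(b_j^-+b_j^+)$.
Let $\tilde K_j$ be the graph of $\theta=s_j(1-\beta\circ\tau_j)$ over $K_j$.
Its boundary is $b_j^+\times\{0\}+b_j^-\times\{s_j\}$. So the chain
$\tilde\sigma_i=\sigma_i\times\{0\}+\sum_jA_{ij}\tilde K_j$ satisfies
\[
  \partial\tilde\sigma_i=b\times\{0\}+b_i^-\times\{0\}
  +\sum_jA_{ij}\big(b_j^-\times\{0\}+b_j^-\times\{s_j\}\big).
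\]
Let $\tilde\sigma_i(t)$ be the rotation of $\tilde\sigma_i$ by $t$ in the circle
direction, and define
\[
  u_0(t)=z\cdot(b\times[t,t+1]),\qquad
  u_j(t)=z\cdot(b_j^-\times[t,t+1]),\qquad
  v_i(t)=z\cdot\tilde\sigma_i(t).
\]
Rotating $\tilde\sigma_i(t)$ to $\tilde\sigma_i(t+1)$ sweeps out a
$(q+1)$-chain. Its boundary has zero intersection number with $z$, which says
that
\[
  u_0(t)+u_i(t)+\sum_jA_{ij}\big(u_j(t)+u_j(t+s_j)\big)=v_i(t)+v_i(t+1).
\]
This is the system~\eqref{e:system}. All the chains that define $y(t)$ and
$v(t)$ lie in $R_t$. By Lemma~\ref{l:local}, $z$ meets $R_t$ for only $O(dn)$
values of $t$. For small $c$, Lemma~\ref{l:system} therefore applies and gives a
set $B$ with $|B|=O(dn)$. Declare $[t,t+1]$ exceptional if $t\in B$ or if $z$
meets $R_t$. If $\Theta$ avoids these intervals, then $z$ misses
$Z\times\Theta$, and $z\cdot(b\times I)=0$ for each arc $I$ of
$\partial D\setminus\Theta$.

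If $z$ is a $q$-cycle, we exchange the roles of the two spheres.
By~\eqref{e:cross} this replaces $A$ by $\bar A$, and we reach the same
conclusion with $a=S^{p-1}\times\{\mathrm{pt}\}\times\{0\}$ in place of $b$. If
$p=q$ we run both arguments and take the union of the exceptional sets. In every
case, writing $k$ for the dimension of $z$, the spheres that we have tested span
$H_{p+q-1-k}(Z)$. This group is dual to $H_{k-1}(Z)$.

Cut $z$ along $Z\times\partial D$ into $z_{\rm in}+z_{\rm out}$. Then
$\partial z_{\rm in}$ is a sum of $(k-1)$-cycles $\gamma_I\subset Z\times I$,
one for each arc $I$. The intersection number in $Z$ of the projection of
$\gamma_I$ with a tested sphere, say $b$, equals $z\cdot(b\times I)=0$. So
$\gamma_I$ is trivial in $Z\times I$. Hence
$\partial z_{\rm in}=\partial e$ for a chain $e$ in
$Z\times(\partial D\setminus\Theta)$. The cycle $z_{\rm in}+e$ is homologous in
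$Z\times D$ to a cycle $e'$ in $Z\times\{\theta\}$, for any
$\theta\in\partial D\setminus\Theta$. The cycle $z_{\rm out}+e+e'$ is as
required.
\end{proof}

\section{Reductions}

In this section we reduce the problem for a closed manifold $X$ of dimension
$m=p+q$ to Proposition~\ref{p:push}. We stretch $X$ across some hypersurfaces,
so that a small cycle must miss a parallel copy of each of them. Stretching
costs volume $O(\ell)$, except where two hypersurfaces cross. At these places we
insert the filling.

A \emph{wall} is an embedded copy of $Y\times[0,1]$ in $X$, where $Y$ is a
compact $(m-1)$-manifold, together with a smooth \emph{weight}
$\omega:Y\to[0,1]$ that vanishes near $\partial Y$. We write $\rho$ for the
coordinate in $[0,1]$. A \emph{system of walls} is a finite set of walls,
independent of $\ell$, such that no three of them meet and every component of
the intersection of two of them is a \emph{block}. By a block we mean a copy of
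$Z\times[0,1]^2$ whose last two coordinates are the coordinates $\rho,\rho'$ of
the two walls, and near which both weights equal $1$.

Given a system of walls, fix a metric $g_0$ on $X$ that equals
$g_Z+\mathrm d\rho^2+\mathrm d\rho'^2$ on each block. Fix a bump function $\chi$
on $[0,1]$ that equals $1$ on $[1/4,3/4]$ and vanishes near the ends. For
$L\ge1$ let
\[
  g_1=g_0+\sum_{\text{walls}}\big(L^{2\chi(\rho)\omega}-1\big)\,\mathrm d\rho^2 .
\]
Each block is now isometric to $Z\times[0,\lambda]^2$, where
$\lambda=\int_0^1L^{\chi}\in[L/2,L]$. Let $\Gamma$ be the boundary of
$[3,\lambda-3]^2$, with its corners rounded in a fixed way so that its curvature
$\kappa$ lies in $[0,1/10]$. We choose $L$ so that $\Gamma$ has length exactly
$\ell$. Then $L$ is within a constant factor of $\ell$.

Let $\theta$ be arc length on $\Gamma$ and let $h$ be the signed distance from
$\Gamma$, positive inside. Near $\Gamma$ the flat metric is
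$\mathrm dh^2+(1-h\kappa(\theta))^2\mathrm d\theta^2$. We multiply the term
$h\kappa$ by a fixed function of $h$ that equals $1$ for $h\le-2$ and $0$ for
$h\ge-1$. This produces a product collar. We then identify the disc bounded by
$\Gamma$ with $D$, matching the coordinates $(h,\theta)$ for $0\le h\le1$, and
give $Z\times D$ the metric of the filling. Doing this in every block yields a
smooth metric $g_2$ on the same manifold $X$.

\begin{lemma}\label{l:g2}
The metric $g_2$ is tame and has volume $O(\ell)$.
\end{lemma}

\begin{proof}
Outside the blocks at most one direction is stretched at each point, so the
volume there is $O(L)$. The part of a square outside $\Gamma$ has area
$O(\ell)$, and each filling has volume $O(\ell)$.

The fillings are tame by Lemma~\ref{l:tame}, and for $-3\le h\le0$ we use the
coordinates $(h,\theta)$. Elsewhere $g_2=g_1$. Take a fixed finite atlas in
which the coordinates of each chart include the functions $\rho$ of the (at most
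two) walls that are stretched in that chart. Around a given point, multiply each
such coordinate by the value of $L^{\chi\omega}$ at the point. Within coordinate
distance $1/\ln\ell$, the ratio of $L^{\chi\omega}$ to this value lies between
two positive constants and has polylogarithmic derivatives. So in the new
coordinates $g_1$ is uniformly comparable to the Euclidean metric and has
polylogarithmic derivatives.
\end{proof}

\begin{lemma}\label{l:avoid}
For each $0<\eps\le1$ there is a constant $c>0$ with the following property. Let
$z$ be a $p$-cycle or a $q$-cycle of size $n\le c\ell^\eps/d$ for $g_2$. Then we
can choose a level $\rho_*\in[1/3,2/3]$ for each wall, and a cycle $z'$
homologous to $z$ and equal to $z$ outside the blocks, such that $z'$ misses the
set $\{\rho=\rho_*,\ \omega\ge\eps\}$ in every wall.
\end{lemma}

\begin{proof}
Cover $z$ by $n$ balls of radius $\delta$, and fix a wall. Suppose that one of
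the balls contains a point of the wall with $\rho\in[1/3,2/3]$ and
$\omega\ge\eps$ that is not in the interior of a filling. On this ball $g_2$ is
uniformly comparable to $g_1$, and $g_1\ge g_0$. So $\chi(\rho)=1$ and
$\omega\ge\eps-O(\delta)$ on the ball. Since $\ell^{O(\delta)}=O(1)$, the
function $\rho$ varies on the ball by $O(\ell^{-\eps})$. We discard all the
levels taken on such balls. They have measure $O(n\ell^{-\eps})$.

In the square of a block, a level $\rho\in[1/3,2/3]$ is a segment that crosses
two straight sides of $\Gamma$. The two crossing points move at speed $L$ as
$\rho$ varies. We discard the level if one of them lies in the exceptional set
of Proposition~\ref{p:push}. Over all blocks, these levels have measure
$O(dn/\ell)$.

For small $c$, every wall has a level $\rho_*$ that was not discarded. In each
block apply Proposition~\ref{p:push}, with $\Theta$ the four points where the
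two chosen levels cross $\Gamma$. Outside the fillings the cycle is unchanged
and misses the required sets. In a filling it lies in
$Z\times(\Gamma\setminus\Theta)$, which misses both levels.
\end{proof}

It remains to choose the walls. In the following theorems $N$ stands for the
volume of the metric. The same statements then hold for an associated
triangulation, which has bounded degree, with $N$ its number of simplices. In
each proof Lemma~\ref{l:scale} gives $N\le\ell\polylog\ell$ and
$\sys_p=\Omega(\ell/d)$. Since $\sys_p=O(N)$, it follows that $N\to\infty$ and
that $\ln N$ and $\ln\ell$ are comparable.

\begin{theorem}\label{t:spheres}
For all $p,q\ge2$, the manifold $S^p\times S^q$ has metrics of bounded geometry
and arbitrarily large volume $N$ for which $\sys_p$ and $\sys_q$ are both at
least $N/\polylog N$.
\end{theorem}

\begin{proof}
Take a band around the equator of each factor, and multiply it by the other
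factor. With weight $1$, these are two walls that meet in a single block. The
complement of one level of each wall consists of four open balls. By
Lemma~\ref{l:avoid} with $\eps=1$, every $p$-cycle or $q$-cycle of size at most
$c\ell/d$ is therefore trivial. Now apply Lemmas~\ref{l:g2} and~\ref{l:scale}.
\end{proof}

\begin{theorem}\label{t:middle}
Let $X$ be a closed manifold of dimension $2p\ge4$ with $H_p(X)\ne0$. Then $X$
has metrics of bounded geometry and arbitrarily large volume $N$ with
$\sys_p\ge N/\polylog N$.
\end{theorem}

\begin{proof}
By Thom's theorem, a finite family of closed $p$-dimensional submanifolds spans
$H_p(X)$. Take two copies of this family and put all their members in general
position. They then meet transversely in finitely many double points, and there
are no triple points. Choose an auxiliary metric in which a neighbourhood of
each double point is a Euclidean ball in $\R^p\times\R^p$, with the two
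submanifolds as the coordinate planes.

Fix a small $r_0>0$. For each submanifold $\Sigma$ take the wall
$\{r_0\le\dist(\cdot,\Sigma)\le2r_0\}$, with
$\rho=\dist(\cdot,\Sigma)/r_0-1$ and weight $1$. Two walls meet only near double
points. There they meet in a product of two spherical shells, which is a block.

Let $z$ be a $p$-cycle of size at most $c\ell/d$, and apply
Lemma~\ref{l:avoid} with $\eps=1$. Each chosen level bounds a tube around its
submanifold. So each connected component of $z'$ is a cycle that lies either
inside or outside each tube. A component that lies in two tubes is contained in
a ball around a double point, and is trivial. Any other component is disjoint
from all the members of at least one of the two families, and is trivial by
Poincar\'e duality. Hence $z$ is trivial, and we apply Lemmas~\ref{l:g2}
and~\ref{l:scale}.
\end{proof}

When $p>q$, submanifolds of dimension $p$ no longer meet in points, and they
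need not span $H_p(X)$. We use only the submanifolds of dimension $q$, and
enlarge the rest of the manifold instead.

\begin{theorem}\label{t:general}
Let $X$ be a closed manifold of dimension $m=p+q$, where $p>q\ge2$ and
$H_q(X)\ne0$. Then $X$ has metrics of bounded geometry and arbitrarily large
volume $N$ with
\[
  \sys_p\ge N/\polylog N\qquad\text{and}\qquad
  \sys_q\ge N^{1/(m+1)}/\polylog N .
\]
\end{theorem}

\begin{proof}
Let $\eps=1/(m+1)$. By Thom's theorem and general position, $H_q(X)$ is spanned
by finitely many disjoint connected closed submanifolds. Give them disjoint
tubular neighbourhoods, with radial coordinate $r\in[0,8]$. In each submanifold
$\Sigma$ choose a disc with radial coordinate $r'\in[0,3]$, and trivialize the
normal bundle orthogonally over this disc. We use two walls for each $\Sigma$.
\begin{itemize}
\item The first is $\{1\le r\le2\}$, with $\rho=r-1$ and weight $1$.
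\item The second is $\{1\le r'\le2,\ r\le8\}$, with $\rho=r'-1$. Its weight is a
non-increasing function of $r$ that equals $1$ for $r\le3$, equals $\eps$ for
$4\le r\le7$, and vanishes near $r=8$.
\end{itemize}
These two walls meet in one block.

Let $\psi$ be a fixed bump function on $X$ that vanishes on the tubes
$\{r\le4\}$ and equals $1$ outside the tubes $\{r<5\}$. Put
$g_3=\ell^{2\eps\psi}g_2$. On the support of $\psi$ all weights are at most
$\eps$, so this set has $g_2$-volume $O(\ell^\eps)$ and $g_3$-volume
$O(\ell^{\eps+m\eps})=O(\ell)$. Thus $g_3$ has volume $O(\ell)$. It is also
tame: in the proof of Lemma~\ref{l:g2}, multiply all coordinates further by the
value of $\ell^{\eps\psi}$ at the given point. Since $g_3\ge g_2$, the size of a
cycle for $g_2$ is at most its size for $g_3$.

Let $z$ be a $p$-cycle of size at most $c\ell/d$ for $g_3$. Apply
Lemma~\ref{l:avoid} with exponent $1$. Then $z'$ misses the boundary of a tube
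around each $\Sigma$. Its part inside a tube is trivial, because
$H_p(\Sigma)=0$. Its part outside the tubes misses every $\Sigma$, and is
trivial by Poincar\'e duality.

Now let $z$ be a $q$-cycle with connected support and of size at most
$c\ell^\eps/d$ for $g_3$. Its $g_3$-diameter is $o(\ell^\eps)$. Outside the
tubes $\{r<5\}$ we have $g_3\ge\ell^{2\eps}g_0$. So if $z$ has a point outside
the tubes $\{r<6\}$, then it lies in a $g_0$-ball of radius $o(1)$ and is
trivial. Otherwise $z$ lies in the tube $\{r<6\}$ around a single $\Sigma$.
Apply Lemma~\ref{l:avoid} with exponent $\eps$. The cycle $z'$ lies in the same
tube, where the second wall has weight at least $\eps$. So its projection to
$\Sigma$ misses a sphere $\{r'=\text{const}\}$. A $q$-cycle that misses a point
of the connected $q$-manifold $\Sigma$ is trivial in $\Sigma$. Hence $z'$ is
trivial in the tube.

The theorem follows from Lemma~\ref{l:scale}, applied to $g_3$.
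\end{proof}

Combining these theorems with~\eqref{e:abg} answers the question of Section~3.1
for every manifold.

\begin{corollary}\label{c:all}
Let $X$ be a closed $m$-manifold with $H_k(X)\ne0$, where $1\le k\le m-1$. Then
$X$ has power-law freedom in dimensions $(k,m-k)$ if and only if
$2\le k\le m-2$. In that range $\fr_k(X)\ge1+1/(m+1)$, and $\fr_k(X)=2$ whenever
$m=2k$ or $X=S^k\times S^{m-k}$.
\end{corollary}

In particular, all the freedom exponents of closed 4-manifolds are determined:
whenever they are defined, $\fr_1=\fr_3=1$ and $\fr_2=2$. The value $2$ is the
one reached in~\cite{FH} by a sequence of 11-manifolds.

Finally, a triangulated 4-manifold defines a quantum code with a qubit on each
triangle~\cite{FML}. Its distance is the least number of triangles in a
non-trivial 2-cycle or 2-cocycle. For the 4-torus this is the four-dimensional
toric code, whose distance on the standard grid is of order $\sqrt N$.

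\begin{corollary}
Every closed 4-manifold with $H_2\ne0$, and in particular the 4-torus, has
bounded-degree triangulations with arbitrarily many simplices $N$ whose code has
distance at least $N/\polylog N$.
\end{corollary}

\begin{proof}
Take the triangulations given by Theorem~\ref{t:middle}, which bounds the
cycles. A non-trivial cocycle with $n$ triangles is dual to a non-trivial
2-cycle contained in the stars of these triangles. This cycle is covered by
$O(n)$ simplices, so it has size $O(n)$ for $g_2$. The proof of
Theorem~\ref{t:middle} then gives $n=\Omega(\ell/d)$.
\end{proof}

\end{document}
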